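\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}\newcommand{\cR}{\mathcal R}\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}\newcommand{\cZ}{\mathcal Z}\newcommand{\cA}{\mathcal A}
\newcommand{\Var}{\operatorname{Var}}\newcommand{\1}{\mathbf 1}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem{thmx}{Theorem}\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\title[Weak disorder without Cole--Hopf]{The weak disorder phase of discretized KPZ equations without the Cole--Hopf transformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

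\begin{document}

\begin{abstract}
We study nonlinear discretizations of the Kardar--Parisi--Zhang (KPZ) equation in dimensions $d\geq3$, driven by bounded i.i.d.\ noise of fixed strength $\beta$. The growth rule ranges over a $C^2$-neighborhood of the rule satisfied by the free energy of the directed polymer, so that in general no Cole--Hopf transformation is available. For every $\beta$ below the critical point $\beta_c$ of the polymer and all rules in a small enough neighborhood, we prove that the height has bounded fluctuations, and that its spatial averages fluctuate with an exponent as close as desired to that of the polymer. Beyond the $L^2$-regime this is not the Edwards--Wilkinson exponent, and the averages have the tails of a totally skewed stable law, up to small errors in the exponents. For $\beta>\beta_c$ we prove localization. Thus the phase transition, and the anomalous flat phase that precedes it, persist in models that are not linearizable.
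\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
The KPZ equation
\begin{equation}\label{eq:KPZ}
\partial_th=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\beta\dot W
\end{equation}
was proposed in \cite{KPZ} as a description of growing interfaces in general. Its quadratic term stands for the first relevant term in the expansion of an arbitrary slope-dependent velocity. In dimensions $d\geq3$ one expects a flat interface for small $\beta$ and a transition to strong coupling as $\beta$ increases, whatever the details of the growth mechanism.

\smallskip The rigorous theory of this transition rests on one such detail. When the nonlinearity is exactly quadratic, $e^h$ solves a linear equation and is the partition function of a directed polymer. For the polymer, the flat phase is now well understood, and it has two parts. For $\beta<\beta_2$, spatial averages of $h$ have Gaussian Edwards--Wilkinson fluctuations \cite{CNN,LZ}. For $\beta_2<\beta<\beta_c$ the interface is still flat, but the fluctuations are polynomially larger and their exponent varies with $\beta$. This was discovered by Junk \cite{J22} for $e^h$ and transferred to $h$ by Junk and Nakajima \cite{JN}, who conjecture that the scaling limit is driven by a L\'evy noise.

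\smallskip In this paper we ask whether these are properties of growth, or only of the linear equation. Linearity provides an explicit growth velocity, a martingale, and the heat kernel as annealed transition probability. An arbitrarily small change of the growth rule removes all three. Moreover, a change of size $\eps$ moves the height at time $n$ by as much as $\eps n$, while the quantities of interest are of order one or smaller.

\smallskip We show that the picture is nevertheless stable, at every $\beta\neq\beta_c$. The perturbation of the rule is small but does not depend on $n$, and the noise is not assumed to be small.

\subsection{The directed polymer model}
Let $d\geq3$ and let $(\omega_{n,x})_{n\geq0,x\in\Z^d}$ be i.i.d., non-degenerate and bounded, with law $\P$. After rescaling $\beta$ we may assume $|\omega_{n,x}|\leq1$. Set $\lambda(\beta)\coloneqq\log\E[e^{\beta\omega_{1,0}}]$. With $E$ the expectation for the simple random walk $(X_k)$ started at $0$, the partition functions are
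\[
\widehat Z_n(y)\coloneqq E\Big[e^{\beta\sum_{k=1}^n\omega_{k,X_k}-n\lambda(\beta)}\1_{X_n=y}\Big],\qquad Z_n\coloneqq\sum_y\widehat Z_n(y).
\]
There is $\beta_c>0$ such that the martingale $Z_n$ has a positive limit for $\beta<\beta_c$ and tends to zero for $\beta>\beta_c$ \cite{B89,CY}. We assume $\beta_c<\infty$, which holds for instance when $\omega_{1,0}$ has no atom at its essential supremum. Define
\[
p^*(\beta)\coloneqq\sup\Big\{p\geq1:\sup_n\E[Z_n^p]<\infty\Big\},\qquad \mathfrak f(\beta)\coloneqq\lim_{n\to\infty}\frac1n\E[\log Z_n].
\]
The following theorem contains everything that we use about the polymer.

\begin{thmx}\label{thmx:polymer}
\begin{enumerate}
\item[(i)] The map $p^*$ is a continuous decreasing bijection from $(0,\beta_c]$ to $[1+\frac2d,\infty)$.
\item[(ii)] For $0<\beta\leq\beta_c$, $\P(\sup_{n,y}\widehat Z_n(y)>u)\asymp u^{-p^*(\beta)}$ as $u\to\infty$.
\item[(iii)] For $\beta\leq\beta_c$ and $1\leq q<p^*(\beta)$ there is $C$, non-decreasing in $\beta$, such that $\E[\widehat Z_n(y)^q]\leq Cn^{-dq/2}e^{-|y|^2/(Cn)}$ for all $n\geq1$ and $y\in\Z^d$.
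\item[(iv)] The function $\mathfrak f$ is non-increasing, and $\mathfrak f(\beta)<0$ for $\beta>\beta_c$.
\end{enumerate}
\end{thmx}

Part (i) is \cite[Proposition 1.1]{JLnear} and part (ii) is \cite[Theorem 2.1]{JLtail}. Part (iii) is \cite[Corollary 3]{JLllt}, which extends \cite{J23}. For part (iv), see \cite{CY} and \cite{JLstrong}. We let $\beta_2\in(0,\beta_c)$ be the solution of $p^*(\beta_2)=2$ and write
\begin{equation}\label{eq:xi}
\bar p\coloneqq p^*(\beta)\wedge2,\qquad \xi=\xi(\beta)\coloneqq\frac d2-\frac{1+d/2}{\bar p}.
\end{equation}
Thus $\xi$ equals the Edwards--Wilkinson exponent $\frac{d-2}4$ for $\beta\leq\beta_2$, and it decreases to $0$ on $[\beta_2,\beta_c]$.

\subsection{Nonlinear growth rules}
Let $\mathcal N$ be the set of the $2d$ neighbors of the origin. A \emph{rule} $\phi\colon\R^{\mathcal N}\to\R$ defines a growing interface by
\begin{equation}\label{eq:growth}
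H_0\equiv0,\qquad H_n(x)=\phi\big((H_{n-1}(x+e))_{e\in\mathcal N}\big)+\beta\omega_{n,x}.
\end{equation}
For $f\in\mathcal C_c(\R^d)$ we consider the fluctuation field
\[
K_n(f)\coloneqq n^{-d/2}\sum_{x\in\Z^d}f(x/\sqrt n)\big(H_n(x)-\E[H_n(x)]\big).
\]
The polymer corresponds to the rule
\[
\phi_0(a)\coloneqq\log\Big(\frac1{2d}\sum_{e\in\mathcal N}\exp a(e)\Big),
\]
for which $H_n(0)$ is distributed as $\beta\omega_{0,0}+\log Z_{n-1}+(n-1)\lambda(\beta)$. For the logarithms of the partition functions, \cite{JN} shows that the fluctuation field has size $n^{-\xi+o(1)}$ in probability when $\beta<\beta_c$.

\smallskip Let $I$ be a finite set, and let $F\colon\R^I\to\R$ be $C^2$ and non-decreasing, with $F(a+c)=F(a)+c$ for constants $c$. Then $\nabla F(a)$ is a probability measure on $I$. We call $F$ \emph{$\eps$-pinched} if in addition
\begin{equation}\label{eq:pinch}
(1-\eps)\Var_{\nabla F(a)}(b)\leq D^2F(a)[b,b]\leq(1+\eps)\Var_{\nabla F(a)}(b)\qquad\text{for all }a,b\in\R^I.
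\end{equation}
The rule $\phi_0$ satisfies this with $\eps=0$. Our class of rules is
\[
\cR_\eps\coloneqq\big\{\phi:\ \phi\text{ is $\eps$-pinched},\ \phi(0)=0,\ |2d\,\partial_e\phi(0)-1|\leq\eps\text{ for all }e\in\mathcal N\big\}.
\]
No lattice symmetry is assumed.

\begin{remark}
For any $g\in C^2(\R^{\mathcal N})$ and all sufficiently small $|t|$, the rule
\[
\phi(a)=\phi_0(a)+t\big(g(\nabla\phi_0(a))-g(\nabla\phi_0(0))\big)
\]
belongs to $\cR_\eps$. Indeed, let $\varrho=\nabla\phi_0(a)$ and let $b$ be centered under $\varrho$. The first two derivatives of $\varrho(e)$ in direction $b$ are $\varrho(e)b(e)$ and $\varrho(e)(b(e)^2-\Var_\varrho(b))$. Hence $\partial_e\phi=(1+O(t))\varrho(e)$ and $D^2\phi[b,b]=(1+O(t))\Var_\varrho(b)$, uniformly in $a$. In particular, one may add to $\phi_0$ a small multiple of any compactly supported $C^2$ function of the height differences, normalized to vanish at $0$.
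\end{remark}

The role of the polymer measure is played by the linearization of \eqref{eq:growth}, as in \cite{Csuper}. Given $\omega$, consider the Markov chain that runs backward in time and jumps from $(n,x)$ to $(n-1,x+e)$ with probability $\partial_e\phi(H_{n-1}(x+\cdot))$. Let $\mu_{s,n}(x,z)$ be its transition probability from $(n,x)$ to $(s,z)$. The \emph{replica overlap} is
\[
I_n\coloneqq\sum_z\mu_{0,n}(0,z)^2 .
\]

\subsection{The main results}
We first show that the interface is flat and that the chain is delocalized.

\begin{thm}\label{thm:flat}
Let $0<\beta<\beta_c$ and $\eta>0$. There exists $\eps>0$ such that for every $\phi\in\cR_\eps$ the following hold, for some $v\in\R$ and $C>0$.
\begin{enumerate}
\item[(i)] For all $n\in\N$ and $u\geq0$,
\[
\P(H_n(0)-vn\leq-u)\leq Ce^{-u^2/C},\qquad \P(H_n(0)-vn\geq u)\leq Ce^{-(\bar p-\eta)u}.
\]
Conversely, $\sup_n\P(H_n(0)-vn\geq u)\geq e^{-(p^*+\eta)u}$ for all large $u$.
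\item[(ii)] For all $n\in\N$, $\E[I_n]\leq Cn^{-\frac d2(\bar p-1)+\eta}$.
\end{enumerate}
\end{thm}

Our main result describes the large-scale fluctuations.

\begin{thm}\label{thm:main}
Let $0<\beta<\beta_c$ and $\eta>0$. There exists $\eps>0$ such that the following hold for every $\phi\in\cR_\eps$ and every non-negative $f\in\mathcal C_c(\R^d)$ with $f\not\equiv0$.
\begin{enumerate}
\item[(i)] $\displaystyle\lim_{n\to\infty}\P\big(n^{-\xi-\eta}\leq|K_n(f)|\leq n^{-\xi+\eta}\big)=1$.
\item[(ii)] If $\beta\geq\beta_2$, then for all large $n$ and all $y\in[\eta,\xi-\eta]$,
\[
n^{-p^*y-\eta}\leq\P\big(K_n(f)\geq n^{-\xi+y}\big)\leq n^{-p^*y+\eta},\qquad
\P\big(K_n(f)\leq-n^{-\xi+\eta}\big)\leq e^{-n^\eta}.
\]
\end{enumerate}
\end{thm}

For $\beta_2<\beta<\beta_c$ and small $\eta$, part (i) gives $n^{(d-2)/4}|K_n(f)|\to\infty$ in probability. All these interfaces are therefore flat and yet outside the Edwards--Wilkinson class. By part (ii), $n^\xi K_n(f)$ has a right tail of index close to $p^*$ and a very light left tail, like a stable variable without negative jumps. On the other side of $\beta_c$ we have localization.

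\begin{thm}\label{thm:strong}
Let $\beta>\beta_c$. There exists $\eps>0$ such that, for every $\phi\in\cR_\eps$,
\[
\liminf_{n\to\infty}\frac1n\sum_{k<n}\E[I_k]>0\qquad\text{and}\qquad\liminf_{n\to\infty}\frac1n\log\E\big[e^{H_n(0)-\E[H_n(0)]}\big]>0.
\]
\end{thm}

\begin{cor}\label{cor:transition}
For every $\eta\in(0,\beta_c)$ there exists $\eps>0$ such that each $\phi\in\cR_\eps$ has a phase transition within distance $\eta$ of $\beta_c$, in the following sense. For all $\beta\leq\beta_c-\eta$ we have $\sup_n\Var(H_n(0))<\infty$ and $\sum_n\E[I_n]<\infty$. For all $\beta\in[\beta_c+\eta,1/\eta]$ the conclusion of Theorem~\ref{thm:strong} holds.
\end{cor}

\begin{remark}
The loss $\eta$, and the dependence of $\eps$ on $\beta$, cannot be avoided. The rule $\theta^{-1}\phi_0(\theta\,\cdot)$ lies in $\cR_{|\theta-1|}$ and gives the polymer at inverse temperature $\theta\beta$. So the critical point and the exponents do move with the rule.
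\end{remark}

\subsection{Discussion of related work}
For the quadratic equation in $d\geq3$, Edwards--Wilkinson fluctuations were obtained at small coupling in \cite{MU,DGRZ} and in the whole $L^2$-regime in \cite{CNN,LZ}. The results beyond the $L^2$-regime \cite{J22,J23,JLstrong,JLtail,JLllt,JLnear,JN} all use the linear structure. For $\phi=\phi_0$, Theorem~\ref{thm:flat} and Theorem~\ref{thm:main}(i) are essentially contained in \cite{JLtail,JN}.

\smallskip Non-quadratic growth has mostly been studied in limits where the nonlinearity or the noise vanishes with the scale. See \cite{HQ,HX} for $d=1$, \cite{twoD} for $d=2$, and \cite{Clocal} for a local statement in every dimension. Unterberger \cite{U} obtains PDE estimates for convex nonlinearities by comparison with the quadratic equation. At fixed noise, Chatterjee \cite{Csuper} proved $\Var(H_n(0))\leq Cn/\log n$ for a class of rules that contains $\cR_\eps$, when the noise is a Lipschitz function of a Gaussian. We know of no earlier result that locates the transition, or finds a flat phase outside the Edwards--Wilkinson class, for a growth model with bounded i.i.d.\ noise and no Cole--Hopf transformation.

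\smallskip Let us also say what is not proved here. We do not identify a limit law for $K_n(f)$, nor show that its exponent exists as a limit for a fixed $\phi$. We do not treat rules far from $\phi_0$. Above $\beta_c$ we prove localization, but not divergence of the variance.

\subsection{Further notation}
Throughout, $\phi\in\cR_\eps$ with $\eps\leq\frac12$, and $\theta_\pm\coloneqq1\pm\eps$. We define
\begin{equation}\label{eq:v}
v\coloneqq\lim_{n\to\infty}\frac1{\theta_+n}\log\E\big[e^{\theta_+H_n(0)}\big],\qquad h_n\coloneqq H_n-vn.
\end{equation}
The limit exists by Lemma~\ref{lem:velocity}. For $s\leq n$, let $S_{s,n}g$ be the height at time $n$ obtained from the height $g$ at time $s$ by the recursion in \eqref{eq:growth}, with $v$ subtracted at each step. The map $S_{s,n}$ uses only the noise at times $s+1,\dots,n$. We have $h_n=S_{s,n}h_s$, and by the chain rule $\mu_{s,n}(x,\cdot)$ is the gradient of $g\mapsto S_{s,n}g(x)$ at $g=h_s$.

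\smallskip We allow $g$ to take the value $-\infty$, by monotone limits. The substitute for the point-to-point free energy is
\[
G_{s,n}(x,z)\coloneqq S_{s,n}(\log\1_z)(x),\qquad\text{and we set}\quad Q_n^\pm(z)\coloneqq\E\big[e^{\theta_\pm G_{0,n}(0,z)}\big].
\]
We write $\langle\cdot,\cdot\rangle$ for the pairing of a measure with a function, and $|\cdot|$ for the maximum norm on $\R^d$. Constants $c,C>0$ may change from line to line. A sequence is called \emph{negligible} if it decays faster than every power of $n$.

\subsection{Structure of the proof}
The following estimates are the core of the paper.

\begin{prop}\label{prop:key}
Let $0<\beta<\beta_c$ and $\zeta\in(0,1)$. If $\eps$ is small enough, then for every $\phi\in\cR_\eps$ there are exponents $\max\{1+\frac2d,\bar p-\zeta\}<q\leq p\leq2$, a vector $w\in[-1,1]^d$ and $C>0$ such that the following hold for all $n\in\N$ and $0\leq s\leq n$.
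\begin{enumerate}
\item[(i)] $\E[e^{qh_n(0)}]\leq C$, and $\P(h_n(0)\leq-u)\leq Ce^{-u^2/C}$ for $u\geq0$.
\item[(ii)] $\sum_z\E[\mu_{s,n}(0,z)^p]\leq Cn^\zeta(1+n-s)^{-\frac d2(p-1)}$.
\item[(iii)] Uniformly in $s$, the expected mass of $\mu_{s,n}(0,\cdot)$ outside the box
\[
B_{s,n}\coloneqq\big\{z\in\Z^d:|z-(n-s)w|\leq(1+n-s)^{1/2}n^\zeta\big\}
\]
is negligible.
\item[(iv)] For all large $u$ there is $\ell\leq Cu$ with $\P(h_\ell(0)\geq u)\geq e^{-(p^*+\zeta)u}$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:flat} assuming Proposition~\ref{prop:key}]
Take $\zeta\leq\eta/(1+d/2)$. Part (i) follows from Proposition~\ref{prop:key}(i) and (iv) and the Markov inequality. Since $p\leq2$, part (ii) follows from Proposition~\ref{prop:key}(ii) with $s=0$.
\end{proof}

Our starting point is that \eqref{eq:pinch} is preserved under composition, with the same $\eps$. The evolution over \emph{any} length of time is therefore convex in the variable $e^{\theta_-h}$ and concave in the variable $e^{\theta_+h}$. This determines $v$ without computing it. As long as $\E[e^{qh_n}]$ is bounded, the two variables differ by $O(\eps)$ in $L^1$. We deduce that certain annealed kernels form a convolution semigroup, up to an error $O(\eps)$ that does not grow with time. This is enough for an almost diffusive heat kernel bound. A renewal inequality turns that bound into a bound on $\E[e^{qh_{n+1}}]$, which closes an induction on $n$. In this induction, the comparison with the polymer is needed only up to a fixed finite time.

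\subsection{Outline}
Section~\ref{sec:prel} collects the consequences of \eqref{eq:pinch}. The two halves of the induction are in Sections~\ref{sec:kernel} and~\ref{sec:moments}. Section~\ref{sec:spread} bounds the spread of the backward chain. In Section~\ref{sec:fluct} we prove Proposition~\ref{prop:key}(iv) and Theorem~\ref{thm:main}. In Section~\ref{sec:strong} we prove Theorem~\ref{thm:strong} and Corollary~\ref{cor:transition}.

\section{Preliminaries}\label{sec:prel}

\begin{lem}\label{lem:pinch}
Let $F\colon\R^I\to\R$ be $\eps$-pinched. Put $F_\pm(u)\coloneqq\exp\big(\theta_\pm F(\theta_\pm^{-1}\log u)\big)$ and $G(z)\coloneqq F(\log\1_z)$.
\begin{enumerate}
\item[(i)] $F_-$ is convex and $F_+$ is concave. For $a,b\in\R^I$,
\begin{equation}\label{eq:tangent}
\theta_-^{-1}\log\langle\nabla F(a),e^{\theta_-b}\rangle\leq F(a+b)-F(a)\leq\theta_+^{-1}\log\langle\nabla F(a),e^{\theta_+b}\rangle.
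\end{equation}
\item[(ii)] For $a\in\R^I$ and $u,u'\in[0,\infty)^I$,
\begin{align}
\partial_zF(a)&\leq e^{\theta_-(a(z)+G(z)-F(a))},\label{eq:mu}\\
|F_-(u)-F_-(u')|&\leq\sum_z|u(z)-u'(z)|\,e^{\theta_-G(z)}.\label{eq:lip}
\end{align}
\item[(iii)] For all $\omega$, $s\leq n$ and $x$, the function $g\mapsto S_{s,n}g(x)$ is $\eps$-pinched.
\end{enumerate}
\end{lem}

\begin{proof}
For $u=e^{\theta_\pm a}$, direct differentiation gives
\[
\frac{d^2}{dt^2}F_\pm\big(u(1+tb)\big)\Big|_{t=0}=F_\pm(u)\Big(\theta_\pm^{-1}D^2F(a)[b,b]-\Var_{\nabla F(a)}(b)\Big).
\]
This proves the convexity and the concavity. Both functions are homogeneous of degree one, so their tangent planes pass through the origin. Thus $F_-(u')\geq\nabla F_-(u)\cdot u'$ and $F_+(u')\leq\nabla F_+(u)\cdot u'$. Since $\partial_zF_\pm(u)=F_\pm(u)\partial_zF(a)/u(z)$, this is \eqref{eq:tangent}.

Letting $a+b\downarrow\log\1_z$ in the first inequality of \eqref{eq:tangent} gives \eqref{eq:mu}. This inequality says that $0\leq\partial_zF_-\leq e^{\theta_-G(z)}$, which implies \eqref{eq:lip}.

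For (iii), it suffices to show that $F=\Phi((\Psi_y)_y)$ is $\eps$-pinched whenever $\Phi$ and all $\Psi_y$ are. With $b'(y)\coloneqq\langle\nabla\Psi_y,b\rangle$, the chain rule and the law of total variance read
\begin{align*}
D^2F[b,b]&=D^2\Phi[b',b']+\sum_y\partial_y\Phi\;D^2\Psi_y[b,b],\\
\Var_{\nabla F}(b)&=\Var_{\nabla\Phi}(b')+\sum_y\partial_y\Phi\;\Var_{\nabla\Psi_y}(b).
\end{align*}
Comparing term by term gives \eqref{eq:pinch}.
\end{proof}

We often use \eqref{eq:lip} with $u'=0$, where $F_-(0)=0$. The next lemma replaces the identity $\E[Z_n]=1$. For $\sigma\in\R^d$, let $Y_n(\sigma)\coloneqq S_{0,n}g(0)$ with $g(y)=\sigma\cdot y$.

\begin{lem}\label{lem:velocity}
The limit $\psi(\sigma)\coloneqq\lim_n(\theta_+n)^{-1}\log\E[e^{\theta_+Y_n(\sigma)}]$ exists, and for all $n$,
\begin{equation}\label{eq:slope}
\E\big[e^{\theta_-(Y_n(\sigma)-n\psi(\sigma))}\big]\leq1\leq\E\big[e^{\theta_+(Y_n(\sigma)-n\psi(\sigma))}\big].
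\end{equation}
The limit in \eqref{eq:v} exists as well, $\psi(0)=0$, and
\begin{equation}\label{eq:normal}
\E\big[e^{\theta_-h_n(0)}\big]\leq1\leq\E\big[e^{\theta_+h_n(0)}\big].
\end{equation}
\end{lem}

\begin{proof}
Let $b_n^\pm\coloneqq\theta_\pm^{-1}\log\E[e^{\theta_\pm Y_n(\sigma)}]$. By translation invariance,
\[
\E\big[e^{\theta_\pm S_{0,k}g(y)}\big]=e^{\theta_\pm(g(y)+b_k^\pm)}.
\]
We condition on the noise after time $k$ and apply the Jensen inequality to $F_\pm$, where $F=S_{k,k+l}(\cdot)(0)$. This gives $b^+_{k+l}\leq b_k^++b_l^+$ and $b^-_{k+l}\geq b_k^-+b_l^-$. Since $b_n^-\leq b_n^+$, Fekete's lemma yields
\[
b_n^-/n\leq\lim_kb_k^-/k\leq\lim_kb_k^+/k\leq b_n^+/n,
\]
which is \eqref{eq:slope}. The argument does not depend on the constant subtracted at each step. With that constant equal to $0$ and $\sigma=0$, it shows that $v$ exists.
\end{proof}

\begin{lem}\label{lem:compare}
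We have $|v|\leq\beta$ and $|v-\lambda(\beta)|\leq C\eps$. For fixed $n$, evaluate $\widehat Z_n$ in the reversed environment $(\omega_{n-k,x})_{k,x}$. Then, for every $g$,
\begin{equation}\label{eq:compare}
e^{-2\beta-C\eps n}\langle\widehat Z_n,e^g\rangle\leq e^{S_{0,n}g(0)}\leq e^{2\beta+C\eps n}\langle\widehat Z_n,e^g\rangle.
\end{equation}
Moreover, $\|\phi-\phi_0\|_\infty\leq C\eps$. Here $C$ depends only on $d$ and on an upper bound for $\beta$.
\end{lem}

\begin{proof}
Taking $n=1$ in \eqref{eq:normal} gives $\lambda(\theta_-\beta)/\theta_-\leq v\leq\lambda(\theta_+\beta)/\theta_+$, whence the bounds on $v$. By \eqref{eq:tangent}, $\phi(b)$ lies between the two numbers $\theta_\pm^{-1}\log\langle\nabla\phi(0),e^{\theta_\pm b}\rangle$. We may assume $\max b=0$. Then $\sum_{e}\exp(\theta b(e))\in[1,2d]$, and its derivative in $\theta\in[\frac12,\frac32]$ is bounded uniformly in $b$. Hence $\|\phi-\phi_0\|_\infty\leq C\eps$.

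Each step of the recursion is monotone and commutes with constants. So replacing $(\phi,v)$ by $(\phi_0,\lambda(\beta))$ changes $S_{0,n}g(0)$ by at most $C\eps n$. After this replacement,
\[
e^{S_{0,n}g(0)}=E\Big[e^{\beta\sum_{k=0}^{n-1}\omega_{n-k,X_k}-n\lambda(\beta)+g(X_n)}\Big].
\]
Summing over $k=1,\dots,n$ instead changes the exponent by at most $2\beta$.
\end{proof}

We end with two general inequalities. Let $X$ be a bounded function of finitely many noise variables, and let $X^{s,z}$ be its value after $\omega_{s,z}$ is replaced by an independent copy. Fix $n'$, and let $\cG$ be generated by the noise at times larger than $n'$. Starting from $\cG$, we reveal the remaining variables one at a time, in non-decreasing order of $s$. Let $\cG_{s,z}$ be the sigma field obtained once $\omega_{s,z}$ has been revealed. The von Bahr--Esseen inequality for martingales \cite{vBE} gives, for $1\leq p\leq2$,
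\begin{equation}\label{eq:vbe}
\E\big[|X-\E[X|\cG]|^p\big]\leq2\sum_{s\leq n'}\sum_z\E\Big[\big|\E[X-X^{s,z}|\cG_{s,z}]\big|^p\Big].
\end{equation}

Next, Talagrand's inequality \cite{T} states that $\P(\mathcal B)\,\P(\operatorname{dist}_2(\omega,\mathcal B)\geq t)\leq e^{-t^2/16}$ for product measures on $[-1,1]^m$ and closed convex sets $\mathcal B$. Suppose that $X$ is convex and $C^1$. A point with $X\geq-r$ and $\|\nabla X\|_2\leq r'$ is at distance at least $t/r'$ from the convex set $\{X\leq-r-t\}$. Therefore
\begin{equation}\label{eq:tal}
\P(X\leq-r-t)\;\P\big(X\geq-r,\ \|\nabla X\|_2\leq r'\big)\leq e^{-(t/r')^2/16}.
\end{equation}
This is the usual route to lower tails of partition functions, see \cite{CH,CTT,JN}. It applies to $h_n(x)$, which is convex in $\omega$ because $\phi$ is convex and monotone. Note that
\begin{equation}\label{eq:grad}
\partial h_n(x)/\partial\omega_{s,z}=\beta\mu_{s,n}(x,z),\qquad1\leq s\leq n.
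\end{equation}

\section{An annealed heat kernel bound}\label{sec:kernel}

In Sections~\ref{sec:kernel}--\ref{sec:spread} we fix $\beta<\beta_c$ and exponents
\begin{equation}\label{eq:exponents}
1+\tfrac2d<q<\bar p,\qquad1<\kappa<\tfrac d2(q-1).
\end{equation}
We set $p\coloneqq q/\theta_-$, and take $\eps$ small enough that $p\leq2$ and $\theta_+\leq(1+q)/2$. In the following statement, it is important that $C_1$ does not depend on $C_0$.

\begin{prop}\label{prop:kernel}
There is $C_1=C_1(d,q,\kappa)$ with the following property. For every $C_0$ there is $\eps_0>0$ such that, if $\eps\leq\eps_0$, $N\in\N$ and $\max_{n\leq N}\E[e^{qh_n(0)}]\leq C_0$, then
\[
\sum_zQ_n^-(z)^p\leq C_1(1+n)^{-\kappa}\qquad\text{for all }0\leq n\leq N.
\]
\end{prop}

In this section we work under the hypothesis of the proposition. The constants implied in $O(\eps)$ may depend on $C_0$, but not on $N$.

\subsection{An approximate semigroup}
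Define
\[
m_n^\pm(y)\coloneqq\E\big[e^{\theta_\pm h_n(0)}\mu_{0,n}(0,y)\big],\qquad\nu_n\coloneqq m_n^+/\|m_n^+\|_1.
\]
If $g$ is independent of $S_{s,s+n}$, then \eqref{eq:tangent} with $a=0$ gives
\begin{equation}\label{eq:annealed}
\begin{split}
\E\big[e^{\theta_+S_{s,s+n}g(x)}\big]&\leq\sum_ym_n^+(y)\,\E\big[e^{\theta_+g(x+y)}\big],\\
\E\big[e^{\theta_-S_{s,s+n}g(x)}\big]&\geq\sum_ym_n^-(y)\,\E\big[e^{\theta_-g(x+y)}\big].
\end{split}
\end{equation}
Let $\mathsf p$ be the uniform distribution on $\mathcal N$.

\begin{lem}\label{lem:semigroup}
For $n=k+l\leq N$,
\[
\|m_n^+\|_1=1+O(\eps),\qquad\|\nu_{n}-\nu_k*\nu_l\|_1=O(\eps),\qquad\|\nu_1-\mathsf p\|_1=O(\eps).
\]
\end{lem}

\begin{proof}
For all real $t$,
\begin{equation}\label{eq:close}
|e^{\theta_\pm t}-e^t|\leq\eps|t|\max\{e^{\theta_-t},e^{\theta_+t}\}\leq C\eps(1+e^{qt}).
\end{equation}
Hence $\|m_n^+-m_n^-\|_1=O(\eps)$. By \eqref{eq:normal}, $\|m_n^-\|_1\leq1\leq\|m_n^+\|_1$. So $\|m_n^\pm-\nu_n\|_1=O(\eps)$ for all $n\leq N$, which includes the first claim.

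Let $u\colon\Z^d\to[\frac12,\frac32]$ and $Y\coloneqq S_{0,n}(\log u)(0)$. Two applications of \eqref{eq:annealed} give
\[
\langle m_k^-*m_l^-,u^{\theta_-}\rangle\leq\E[e^{\theta_-Y}],\qquad\E[e^{\theta_+Y}]\leq\langle m_k^+*m_l^+,u^{\theta_+}\rangle.
\]
Since $|Y-h_n(0)|\leq\log2$, both expectations equal $\E[e^Y]+O(\eps)$ by \eqref{eq:close}. Consequently
\[
\E[e^Y]=\langle\nu_k*\nu_l,u\rangle+O(\eps),
\]
uniformly in $u$. The left-hand side does not depend on how $n$ is split. Comparing with the splitting $n=n+0$ gives $\langle\nu_n-\nu_k*\nu_l,u\rangle=O(\eps)$. The second claim follows on taking $u=1+\frac12\operatorname{sign}(\nu_n-\nu_k*\nu_l)$. For $n=1$, the bounds on $\phi-\phi_0$ and $v-\lambda(\beta)$ give $\E[e^Y]=\langle\mathsf p,u\rangle+O(\eps)$, and the third claim follows in the same way.
\end{proof}

\subsection{Decay of the characteristic function}
Each $\nu_n$ is supported on one parity class, so $|\widehat\nu_n|$ is invariant under translation by $(\pi,\dots,\pi)$. It is thus enough to consider frequencies in $\mathbb T\coloneqq[-\frac\pi2,\frac\pi2]\times[-\pi,\pi]^{d-1}$.

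\begin{lem}\label{lem:fourier}
Let $0<\gamma<\frac12$. There is $C=C(d,\gamma)$ such that, if $\eps$ is small enough, then
\[
|\widehat\nu_n(t)|\leq2^{-d}\qquad\text{for all }t\in\mathbb T\setminus\{0\}\text{ and }C|t|^{-1/\gamma}\leq n\leq N.
\]
\end{lem}

\begin{proof}
Choose an integer $J\geq2$ such that $L\coloneqq4(d+2)J^2\leq J^{1/\gamma}$. On the compact set $\{t\in\mathbb T:|t|\geq1/J\}$ we have $|\widehat{\mathsf p}|<1$, so $|\widehat{\mathsf p}|^{T_0}\leq2^{-d-2}$ there for some $T_0\in\N$. For $t\in\mathbb T\setminus\{0\}$, let $j\geq0$ be minimal with $J^j|t|\geq1/J$, and put $\tau(t)\coloneqq T_0L^j$. If $j\geq1$, then $J^j|t|<1$. Thus $\tau(t)\leq C|t|^{-1/\gamma}$ in all cases. We show by induction on $j$ that
\begin{equation}\label{eq:tau}
|\widehat\nu_{\tau(t)}(t)|\leq2^{-d-1}\qquad\text{whenever }\tau(t)\leq N.
\end{equation}

For $j=0$, Lemma~\ref{lem:semigroup} gives $|\widehat\nu_{T_0}(t)|\leq2^{-d-2}+T_0\,O(\eps)$. For $j\geq1$, let $n\coloneqq\tau(Jt)=\tau(t)/L$. The function $|\widehat\nu_n|^2$ is an average of cosines, and $1-\cos(J\alpha)\leq J^2(1-\cos\alpha)$. By the induction hypothesis,
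\[
1-|\widehat\nu_n(t)|^2\geq J^{-2}\big(1-|\widehat\nu_n(Jt)|^2\big)\geq\tfrac34J^{-2}.
\]
Lemma~\ref{lem:semigroup} now gives
\[
|\widehat\nu_{Ln}(t)|\leq e^{-3L/(8J^2)}+L\,O(\eps)\leq2^{-d-2}+L\,O(\eps).
\]
This proves \eqref{eq:tau} for small $\eps$. Finally, for $\tau(t)\leq n\leq N$, the same lemma gives $|\widehat\nu_n(t)|\leq|\widehat\nu_{\tau(t)}(t)|+O(\eps)$.
\end{proof}

A single kernel $\nu_n$ is known only up to $O(\eps)$, which is too crude for a local bound. We obtain one by using all dyadic time scales in succession.

\begin{proof}[Proof of Proposition~\ref{prop:kernel}]
The case $n=0$ is trivial. Fix $\gamma<\frac12$ with $d\gamma(q-1)>\kappa$. Given $1\leq n\leq N$, let $i\coloneqq\lfloor\log_2(n+1)\rfloor$ and write $n=1+2+\dots+2^{i-1}+r$ with $r\geq0$. We apply the first line of \eqref{eq:annealed} on each of these time intervals, starting from $g=\log\1_z$. By Fourier inversion,
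\[
Q_n^+(z)\leq\big(m_1^+*m_2^+*\dots*m^+_{2^{i-1}}*m_r^+\big)(z)\leq(1+O(\eps))^{i+1}\int_{\mathbb T}\prod_{j<i}|\widehat\nu_{2^j}(t)|\,dt.
\]
By Lemma~\ref{lem:fourier}, at least $\log_2(n|t|^{1/\gamma}/C)-2$ of the factors are at most $2^{-d}$. The integral is therefore bounded by
\[
C\int_{\R^d}\min\big\{1,(n|t|^{1/\gamma})^{-d}\big\}\,dt\leq Cn^{-d\gamma}.
\]
So for small $\eps$ we have $\max_zQ_n^+(z)\leq Cn^{-d\gamma+O(\eps)}$ with $C=C(d,\gamma)$. Also $\sum_zQ_n^+(z)\leq\|m_n^+\|_1\leq2$. By the Jensen inequality, $(Q_n^-)^p\leq(Q_n^+)^{q/\theta_+}$, and hence
\[
\sum_zQ_n^-(z)^p\leq2\big(Cn^{-d\gamma+O(\eps)}\big)^{q/\theta_+-1}.
\]
The claim follows from the choice of $\gamma$.
\end{proof}

\section{Moment bounds (Proof of Proposition~\ref{prop:key}(i) and (ii))}\label{sec:moments}

\subsection{A renewal inequality}
Let
\[
M_n\coloneqq\E[e^{qh_n(0)}],\qquad U_n\coloneqq\sum_z\E[e^{qG_{0,n}(0,z)}].
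\]

\begin{prop}\label{prop:moments}
There are $\eps_0,C>0$ such that $M_n\leq C$ and $U_n\leq C(1+n)^{-\kappa}$ for all $\eps\leq\eps_0$, $\phi\in\cR_\eps$ and $n\geq0$.
\end{prop}

We keep the noise in the last $T$ steps and average out the rest. For the polymer, partial averaging of the environment appears in \cite{J23}, and a recursive bound on moments in \cite{JLllt}.

\begin{proof}
\textbf{Step 1: the inequality.} Fix $T\in\N$. For $r\geq T$ define
\[
k_r(z)\coloneqq\E\Big[\E\big[e^{\theta_-G_{0,r}(0,z)}\,\big|\,\omega_{j,\cdot}:j>r-T\big]^p\Big],\qquad k_r\coloneqq\sum_zk_r(z).
\]
Let $n\geq T$, let $g$ be either $0$ or $\log\1_0$, and let $X\coloneqq e^{\theta_-S_{0,n}g(x)}$. We use \eqref{eq:vbe} with $n'=n-T$. Resampling $\omega_{s,z}$ changes $S_{0,s}g$ only at $z$, and by at most $2\beta$. So \eqref{eq:lip} gives
\[
\big|\E[X-X^{s,z}|\cG_{s,z}]\big|\leq e^{2\beta}\,e^{\theta_-S_{0,s}g(z)}\,\E\big[e^{\theta_-G_{s,n}(x,z)}\big|\cG\big].
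\]
The last two factors are independent. With $B\coloneqq4e^{4\beta}$, we obtain
\begin{equation}\label{eq:renewal}
\E\big[e^{qS_{0,n}g(x)}\big]\leq2\,\E\big[\E[X|\cG]^p\big]+B\sum_{s=1}^{n-T}\sum_z\E\big[e^{qS_{0,s}g(z)}\big]\,k_{n-s}(z-x).
\end{equation}

\smallskip\noindent\textbf{Step 2: two bounds on the kernel.} By the Jensen inequality, \eqref{eq:compare} and Theorem~\ref{thmx:polymer}(iii),
\begin{equation}\label{eq:kshort}
k_r\leq U_r\leq C_2e^{C_2\eps r}r^{-\kappa},
\end{equation}
where $C_2$ does not depend on $T$ or $\eps$.

For large $r$ we need a different bound. Since $|v|\leq\beta$, we have $G_{r-T,r}(0,y)\leq2\beta T$, and this quantity equals $-\infty$ for $|y|>T$. Hence \eqref{eq:lip} gives
\begin{equation}\label{eq:lastT}
e^{\theta_-S_{0,r}g(0)}\leq e^{2\beta T}\sum_{|y|\leq T}e^{\theta_-S_{0,r-T}g(y)}\qquad\text{for every }g.
\end{equation}
Put $A_T\coloneqq(2T+1)^de^{2\beta T}$. We take $g=\log\1_z$ and conditional expectations, and then use the triangle inequality in $\ell^p$. This yields
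\begin{equation}\label{eq:klong}
k_r\leq A_T^2\sum_zQ^-_{r-T}(z)^p.
\end{equation}

\smallskip\noindent\textbf{Step 3: the induction.} Choose first $T$ and then $R\geq T$ such that
\[
2BC_2\sum_{r\geq T}r^{-\kappa}\leq\frac14,\qquad BA_T^2C_1\sum_{r>R}(1+r-T)^{-\kappa}\leq\frac14.
\]
This is possible because $\kappa>1$. Set $C_0\coloneqq4A_T^2$. Finally, take $\eps$ so small that $e^{C_2\eps R}\leq2$ and that Proposition~\ref{prop:kernel} applies with this $C_0$.

We claim that $M_n\leq C_0$ for all $n$. For $n\leq T$ this follows from $h_n\leq2\beta n$. Let $n>T$ and assume the claim up to time $n-1$. We use \eqref{eq:kshort} for $r\leq R$, and \eqref{eq:klong} together with Proposition~\ref{prop:kernel} for $r>R$, to get
\begin{equation}\label{eq:half}
B\sum_{r=T}^{n-1}k_r\leq\frac12.
\end{equation}
For $g=0$, \eqref{eq:lastT} and \eqref{eq:normal} show that $\E[X|\cG]\leq A_T$. Thus \eqref{eq:renewal} gives $M_n\leq2A_T^2+C_0/2=C_0$, and the claim is proved. In particular, \eqref{eq:half} holds for all $n$, and $k_r\leq Cr^{-\kappa}$ for all $r\geq T$.

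\smallskip\noindent\textbf{Step 4: the bound on $U_n$.} Take $g=\log\1_0$ in \eqref{eq:renewal} and sum over $x$:
\[
U_n\leq2k_n+B\sum_{s=1}^{n-T}U_sk_{n-s},\qquad n\geq T.
\]
Summing over $n$ up to any finite time and using \eqref{eq:half}, we find $\sum_nU_n\leq C$. Now let $\delta\in(0,1)$ satisfy $\delta^{-\kappa}=\frac32$. The terms with $s\leq\delta n$ contribute at most $Cn^{-\kappa}$. Using \eqref{eq:half} for the other terms, we get
\[
n^\kappa U_n\leq C+\tfrac34\max_{s<n}s^\kappa U_s.
\]
Hence $n^\kappa U_n$ is bounded.
\end{proof}

\subsection{Lower tail and delocalization}

\begin{proof}[Proof of Proposition~\ref{prop:key}(i) and (ii)]
Choose the exponents in \eqref{eq:exponents} with $q>\bar p-\zeta$ and $\kappa>\frac d2(q-1)-\frac\zeta4$. For small $\eps$ we then have $\kappa>\frac d2(p-1)-\frac\zeta2$. The first bound in (i) is Proposition~\ref{prop:moments}. By \eqref{eq:mu} and the independence of $h_s$ and $G_{s,n}$,
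\begin{equation}\label{eq:weighted}
\E\Big[e^{qh_n(0)}\sum_z\mu_{s,n}(0,z)^p\Big]\leq M_sU_{n-s}\leq C(1+n-s)^{-\kappa}.
\end{equation}
By \eqref{eq:normal} and the H\"older inequality, $1\leq e^{-1}+C\,\P(h_n(0)\geq-1)^{1-\theta_+/q}$. So $\P(h_n(0)\geq-1)\geq2c$ for some $c>0$. Now sum \eqref{eq:weighted} over $s$, and use \eqref{eq:grad}, $p\leq2$ and the Markov inequality. For a large constant $C$ we obtain
\[
\P\big(h_n(0)\geq-1,\ \|\nabla h_n(0)\|_2\leq C\big)\geq c.
\]
The lower tail bound in (i) now follows from \eqref{eq:tal}.

In particular, the event $\{qh_n(0)<-\frac\zeta2\log n\}$ has negligible probability. On this event we use $\sum_z\mu_{s,n}(0,z)^p\leq1$, and on its complement we use \eqref{eq:weighted}. This proves (ii).
\end{proof}

\section{Super-diffusive scales (Proof of Proposition~\ref{prop:key}(iii))}\label{sec:spread}

The backward chain has a random drift of order one with long-range correlations, so it is not clear that it stays close to the diffusive scale. We prove this by showing that the velocity $\psi$ of a tilted interface is almost twice differentiable at $0$.

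\smallskip The function $\psi$ is convex, because $Y_n(\sigma)$ is convex in $\sigma$. It satisfies $|\psi(\sigma)|\leq|\sigma|$, because $|Y_n(\sigma)-h_n(0)|\leq n|\sigma|$. Let $w\in[-1,1]^d$ be a subgradient of $\psi$ at $0$, and put
\[
\bar\psi(\sigma)\coloneqq\psi(\sigma)-w\cdot\sigma\geq0,\qquad\Delta(\sigma)\coloneqq\bar\psi(\sigma)+\bar\psi(-\sigma)\leq2|\sigma|.
\]

\begin{lem}\label{lem:Delta}
There is $C>0$ such that for all sufficiently small $\tau,\eps>0$, all $n\in\N$ and all $\sigma\in\R^d$,
\[
n\Delta(\sigma)\leq1\qquad\text{implies}\qquad n\Delta(\tau\sigma)\leq C(\tau^2+\eps).
\]
\end{lem}

\begin{proof}
Let $V(y)\coloneqq\theta_-\sigma\cdot(y-nw)$ and $t\coloneqq\tau\theta_+/\theta_-$. We combine \eqref{eq:annealed} with \eqref{eq:slope}, first for the slopes $\pm\sigma$ and then for $\pm\tau\sigma$. This gives
\[
\langle m_n^-,\cosh V\rangle\leq e,\qquad\langle m_n^+,\cosh(tV)\rangle\geq\frac12\sum_\pm e^{\theta_+n\bar\psi(\pm\tau\sigma)}\geq1+\frac n2\Delta(\tau\sigma).
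\]
Since $\cosh(tV)\leq1+t^2\cosh V$ and $\|m_n^-\|_1\leq1$, we have $\langle m_n^-,\cosh(tV)\rangle\leq1+et^2$.

It remains to compare $m_n^+$ with $m_n^-$. Write $h=h_n(0)$ and $\mu=\mu_{0,n}(0,\cdot)$. By $\cosh(tV)\leq(\cosh V)^t$ and the Jensen and H\"older inequalities,
\begin{align*}
\langle m_n^+-m_n^-,\cosh(tV)\rangle&\leq\E\big[|e^{\theta_+h}-e^{\theta_-h}|\,\langle\mu,\cosh V\rangle^t\big]\\
&\leq\langle m_n^-,\cosh V\rangle^t\;\big\|(e^{\theta_+h}-e^{\theta_-h})e^{-t\theta_-h}\big\|_{L^{1/(1-t)}}.
\end{align*}
For small $t$ we have $|e^{\theta_+h}-e^{\theta_-h}|e^{-t\theta_-h}\leq C\eps(1+e^{qh})^{1-t}$, as in \eqref{eq:close}. By Proposition~\ref{prop:moments}, the last norm is at most $C\eps$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}(iii)]
Let $\tau\coloneqq L^{-(1+\zeta)/2}$. Choose the integer $L$ large, and then $\eps$ small, so that $CL(\tau^2+\eps)\leq1$ in Lemma~\ref{lem:Delta}. For each coordinate vector $e_i$ we have $\Delta(e_i/2)\leq1$. By induction, $L^j\Delta(\tau^je_i/2)\leq1$ for all $j\geq0$.

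Given $r\geq0$, take the smallest $j$ with $L^j\geq1+r$, and let $\sigma=\pm\tau^je_i/2$. Then $r\bar\psi(\sigma)\leq1$ and $|\sigma|\geq c(1+r)^{-(1+\zeta)/2}$. By monotonicity, $G_{0,r}(0,z)\leq Y_r(\sigma)-\sigma\cdot z$. Using \eqref{eq:slope} and the best choice of $i$ and of the sign, we get
\[
Q_r^-(z)\leq e^{\theta_-(r\bar\psi(\sigma)-\sigma\cdot(z-rw))}\leq\exp\big(1-c|z-rw|(1+r)^{-(1+\zeta)/2}\big).
\]
For $r=n-s$ and $z\notin B_{s,n}$, this is at most $\exp(1-cn^{\zeta/2})$. By \eqref{eq:mu} and \eqref{eq:normal},
\[
\E[\mu_{s,n}(0,z)]\leq n\,Q^-_{n-s}(z)+\P(h_n(0)\leq-\log n).
\]
Both terms are negligible, and only the sites with $|z|\leq n$ contribute.
\end{proof}

\section{Fluctuations of the spatial averages (Proof of Theorem~\ref{thm:main})}\label{sec:fluct}

Fix $f\geq0$ with $f\not\equiv0$. Write $f_n(x)\coloneqq n^{-d/2}f(x/\sqrt n)$, $K_n\coloneqq K_n(f)$ and $d_*\coloneqq1+d/2$. In this section $\zeta>0$ is small compared with $\eta$ and $\xi$, and $n$ is large. Constants that multiply $\zeta$ in an exponent depend only on $d$ and $\beta$, so that $\zeta$ and $\eps$ can be chosen independently of $f$.

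\subsection{Upper bounds}
Let $\rho(s,z)\coloneqq\sum_xf_n(x)\mu_{s,n}(x,z)$, so that $\nabla K_n=\beta\rho$ by \eqref{eq:grad}. We claim that
\begin{equation}\label{eq:rho}
\sum_{s=1}^n\sum_z\E[\rho(s,z)^p]\leq Cn^{1-\frac d2(p-1)+(d+1)\zeta}\leq n^{-p\xi+C\zeta}.
\end{equation}
By Proposition~\ref{prop:key}(iii), the terms of $\rho(s,z)$ with $z-x\notin B_{s,n}$ make a negligible contribution. By the H\"older inequality, the $p$-th power of the sum of the other terms is at most
\[
(\#B_{s,n})^{p-1}\sum_xf_n(x)^p\mu_{s,n}(x,z)^p.
\]
Now $\#B_{s,n}\leq C(1+n-s)^{d/2}n^{d\zeta}$ and $\sum_xf_n(x)^p\leq Cn^{-\frac d2(p-1)}$. So the first inequality in \eqref{eq:rho} follows from Proposition~\ref{prop:key}(ii). The second follows from \eqref{eq:xi} and $p>\bar p-\zeta$.

By \eqref{eq:tangent}, resampling $\omega_{s,z}$ changes $h_n(x)$ by at most $C\mu_{s,n}(x,z)$. Thus \eqref{eq:vbe}, with $n'=n$, gives
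\[
\E[|K_n|^p]\leq n^{-p\xi+C\zeta}.
\]
The Markov inequality yields the upper bound on $|K_n|$ in Theorem~\ref{thm:main}(i) and the upper bound on the right tail in (ii).

For the left tail, note that $K_n$ is convex in $\omega$ and that $\|\rho\|_2\leq\|\rho\|_p$. With probability at least $\frac12$, both $|K_n|$ and $\|\nabla K_n\|_2$ are at most $n^{-\xi+\eta/4}$. Therefore \eqref{eq:tal} gives
\[
\P\big(K_n\leq-n^{-\xi+\eta}\big)\leq2e^{-(n^{3\eta/4}-1)^2/16}\leq e^{-n^\eta}.
\]

\subsection{High peaks}
As in \cite{J22}, the large fluctuations are caused by rare peaks that form in logarithmic time. Over such times the comparison with the polymer costs only a small power.

\begin{proof}[Proof of Proposition~\ref{prop:key}(iv)]
By Theorem~\ref{thmx:polymer}(ii), there are $u_1>0$ and $\ell_1\in\N$ such that
\[
\P\Big(\max_{k\leq\ell_1,\,y}\widehat Z_k(y)\geq e^{u_1}\Big)\geq e^{-(p^*+\zeta/2)u_1}.
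\]
We restart the polymer at the first time when this level is reached, from a site where it is reached, and repeat this $j$ times. By the strong Markov property of the environment, $\max_{k\leq j\ell_1}Z_k\geq e^{ju_1}$ with probability at least $e^{-(p^*+\zeta/2)ju_1}$. By a union bound and \eqref{eq:compare}, there is $\ell\leq j\ell_1$ with
\[
\P\big(h_\ell(0)\geq j(u_1-C\eps\ell_1)-2\beta\big)\geq(j\ell_1)^{-1}e^{-(p^*+\zeta/2)ju_1}.
\]
The claim follows for small $\eps$ on taking $j=\lceil(u+2\beta)/(u_1-C\eps\ell_1)\rceil$.
\end{proof}

\subsection{The effect of one peak}
We first find many sites at which a peak would be felt. Apply Proposition~\ref{prop:key} with $\zeta/d$ in place of $\zeta$, and assume $\eps\leq\zeta$. Let
\[
\cD\coloneqq\big\{(s,z):n/4\leq s\leq n/2,\ |z-(n-s)w|\leq2n^{1/2+\zeta/d}\big\},
\]
so that $\#\cD\asymp n^{d_*+\zeta}$. Define
\[
\widetilde\rho(s,z)\coloneqq\sum_xf_n(x)\min\big\{\mu_{s,n}(x,z),\,n^{-d/2+\zeta}\big\}.
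\]
We call $(s,z)\in\cD$ \emph{good} if $\widetilde\rho(s,z)\geq n^{-d/2-2\zeta}$ and $h_s(z)\leq3\zeta\log n$. Let $\cZ$ be the set of good sites.

\begin{lem}\label{lem:good}
For some $c>0$, the probability of the following event tends to one:
\[
\mathcal E_n\coloneqq\Big\{\#\cZ\geq cn^{d_*-\zeta},\ \min_{s\leq n,\,|y|\leq n}h_s(y)\geq-\zeta\log n\Big\}.
\]
\end{lem}

\begin{proof}
The second condition follows from Proposition~\ref{prop:key}(i) and a union bound.

For the first, note that the total mass of $\rho$ at times $n/4\leq s\leq n/2$ is deterministic and of order $n$. We show that passing from this total to $\sum_{\cZ}\widetilde\rho$ loses $o(n)$ in expectation. The mass outside $\cD$ is negligible by Proposition~\ref{prop:key}(iii). By Proposition~\ref{prop:key}(ii) and $p-1>2/d$, the truncation loses, at each time, at most
\[
Cn^{(p-1)(d/2-\zeta)}\,n^{\zeta/d-\frac d2(p-1)}\leq Cn^{-\zeta/d}.
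\]
The sites of $\cD$ with $\widetilde\rho<n^{-d/2-2\zeta}$ carry at most $Cn^{1-\zeta}$. Finally, $\widetilde\rho\leq Cn^{-d/2+\zeta}$ everywhere, and the expected number of sites of $\cD$ with $h_s(z)>3\zeta\log n$ is at most $Cn^{d_*-2\zeta}$. These sites thus carry at most $Cn^{1-\zeta}$ in expectation.

By the Markov inequality, $\sum_{\cZ}\widetilde\rho\geq cn$ with probability tending to one. The uniform bound on $\widetilde\rho$ then gives the claim.
\end{proof}

Given $\Gamma\in[e,n^{d/2-\zeta}]$, let
\[
u\coloneqq\theta_-^{-1}\log(1+\Gamma)+4\zeta\log n,
\]
and let $\ell=O(\log n)$ be as in Proposition~\ref{prop:key}(iv). For $(s,z)\in\cD$ consider the event
\[
\cA_{s,z}\coloneqq\{(S_{s-\ell,s}0)(z)\geq u\}.
\]
It is increasing, and it depends only on the noise in $\Lambda_{s,z}\coloneqq(s-\ell,s]\times(z+[-\ell,\ell]^d)$. Its probability $\pi_n$ satisfies
\begin{equation}\label{eq:pi}
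\pi_n\geq\Gamma^{-p^*}n^{-C_*\zeta},\qquad C_*=C_*(d,\beta).
\end{equation}

By the Harris inequality, $\P(\,\cdot\,|\cA_{s,z})$ stochastically dominates $\P$. By Strassen's theorem \cite{S}, there is a Markov kernel that acts only on the noise in $\Lambda_{s,z}$, never decreases a coordinate, takes values in $\cA_{s,z}$, and maps $\P$ to $\P(\,\cdot\,|\cA_{s,z})$. We call an application of this kernel \emph{planting a peak at $(s,z)$}. Since the events are increasing, later plantings preserve earlier peaks.

Let $\omega'\geq\omega$ be obtained by planting some peaks, and write $h'$ and $K_n'$ for $h$ and $K_n$ evaluated at $\omega'$. The objects $\mu$, $\cZ$ and $\mathcal E_n$ always refer to $\omega$.

\begin{lem}\label{lem:gain}
If $\mathcal E_n$ occurs and a peak is planted at some $(s,z)\in\cZ$, then
\[
h'_s(z)-h_s(z)\geq\theta_-^{-1}\log(1+\Gamma)\qquad\text{and}\qquad K_n'-K_n\geq\tfrac12\Gamma n^{-d/2-2\zeta}.
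\]
\end{lem}

\begin{proof}
By monotonicity, $h'\geq h$ everywhere, and $h_s'(z)\geq u-\zeta\log n$. This gives the first claim. We also have $h_n'\geq S_{s,n}h_s'$. So \eqref{eq:tangent} and $\Gamma\leq n^{d/2-\zeta}$ give
\[
h_n'(x)-h_n(x)\geq\log\big(1+\Gamma\mu_{s,n}(x,z)\big)\geq\tfrac12\Gamma\min\big\{\mu_{s,n}(x,z),\,n^{-d/2+\zeta}\big\}.
\]
It remains to sum against $f_n$.
\end{proof}

\subsection{Lower bounds}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}(ii)]
Here $\xi=d/2-d_*/p^*$. Take $\Gamma=n^{d_*/p^*+y+3\zeta}$, which is admissible because $y\leq\xi-\eta$. Plant one peak, at a uniformly chosen site of $\cD$. By Lemma~\ref{lem:good} and the upper bound on $|K_n|$, the following has probability at least $cn^{-2\zeta}$: the event $\mathcal E_n$ occurs, $|K_n|\leq n^{-\xi+\eta}$, and the chosen site is good. In that case, Lemma~\ref{lem:gain} gives $K_n'\geq n^{-\xi+y}$.

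The law of $\omega'$ has density $(\#\cD\,\pi_n)^{-1}\sum_{(s,z)\in\cD}\1_{\cA_{s,z}}$ with respect to $\P$. Events with disjoint boxes are independent. By \eqref{eq:pi}, the second moment of this density is thus at most
\[
1+\frac{C\ell^{d+1}}{\#\cD\,\pi_n}\leq n^{p^*y+C\zeta}.
\]
The Cauchy--Schwarz inequality gives $\P(K_n\geq n^{-\xi+y})\geq c^2n^{-4\zeta}n^{-p^*y-C\zeta}$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}(i)]
We use the coupling method of \cite{Clower}. It suffices to construct $\omega'$ whose law is at total variation distance $o(1)$ from $\P$, such that
\begin{equation}\label{eq:goal}
K_n'-K_n\geq n^{-\xi-C\zeta}\qquad\text{with probability tending to one.}
\end{equation}
Indeed, with $\delta_n\coloneqq n^{-\xi-\eta}$ we then have
\[
\P(K_n\geq-\delta_n)\leq\P(K_n'>\delta_n)+o(1)\leq\P(K_n>\delta_n)+o(1),
\]
which means that $\P(|K_n|\leq\delta_n)\to0$.

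Mark each site of $\cD$ with probability $\alpha$, independently of everything else, and plant a peak at each marked site. More precisely, we split $\cD$ into $O(\ell^{d+1})$ classes, within each of which the boxes $\Lambda_{s,z}$ are disjoint, and we treat the classes one after another. Applied to $\P$, the step for one class produces the density $\prod(1+\alpha(\1_{\cA_{s,z}}/\pi_n-1))$. Its second moment is at most $\exp(\#\cD\,\alpha^2/\pi_n)$. Markov kernels contract total variation, so the total error is at most the sum of the errors of these steps. The law of $\omega'$ is thus at distance $o(1)$ from $\P$, provided that
\begin{equation}\label{eq:tv}
\#\cD\,\alpha^2/\pi_n\leq Cn^{-\zeta}.
\end{equation}

\smallskip\noindent\textbf{The case $p^*\leq2$.} Take $\alpha=n^{-d_*+2\zeta}$ and $\Gamma^{p^*}=n^{d_*-(C_*+6)\zeta}$. This $\Gamma$ is admissible because $\xi>0$, and \eqref{eq:tv} follows from \eqref{eq:pi}. On $\mathcal E_n$ we have $\alpha\,\#\cZ\geq cn^\zeta$, so some good site is marked with probability tending to one. Lemma~\ref{lem:gain} now gives \eqref{eq:goal}.

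\smallskip\noindent\textbf{The case $p^*>2$.} Here $\xi=\frac{d-2}4$, and we use many small peaks. Take $\Gamma=e$ and $\alpha=n^{-d_*/2-(C_*+1)\zeta}$. Then \eqref{eq:tv} holds and $\alpha n=n^{-\xi-(C_*+1)\zeta}$.

By convexity of $\phi$, the difference $h'-h$ is a non-negative supermartingale along the backward chain. On $\mathcal E_n$, it is at least $1$ at every marked good site. Let $V$ be the number of marked good sites visited by the chain, and let $\mathbf E_x$ be the expectation for the chain started at $(n,x)$. Optional stopping and $\1_{V\geq1}\geq V-V(V-1)/2$ give, on $\mathcal E_n$,
\[
K_n'-K_n\geq\sum_xf_n(x)\mathbf E_x[V]-\frac12\sum_xf_n(x)\mathbf E_x[V(V-1)].
\]
The first sum is the total of $\rho$ over the marked good sites. With probability tending to one there are at least $\alpha\,\#\cZ/2$ such sites, so the sum is at least $c\alpha n^{1-3\zeta}$. The average of the second sum over the marks is at most $C(\alpha n)^2=o(\alpha n^{1-3\zeta})$. This proves \eqref{eq:goal}.
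\end{proof}

\section{Localization (Proof of Theorem~\ref{thm:strong} and Corollary~\ref{cor:transition})}\label{sec:strong}

We adapt the relation between free energy and overlap from \cite{CH,CSY}.

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
The height $H_{k+1}(0)$ arises from the initial height $\beta\omega_{1,\cdot}$ at time $1$. We compare it with the height that arises from $0$ at time $1$, which has the law of $H_k(0)$. By \eqref{eq:tangent},
\[
\E[H_{k+1}(0)]-\E[H_k(0)]\geq\theta_-^{-1}\big(\lambda(\theta_-\beta)+\E[\log W]\big),\qquad W\coloneqq\sum_z\mu(z)e^{\theta_-\beta\omega_{1,z}-\lambda(\theta_-\beta)}.
\]
Here $\mu$ is independent of $\omega_{1,\cdot}$ and distributed as $\mu_{0,k}(0,\cdot)$. We have $W\geq e^{-2\beta}$, $\E[W]=1$ and $\E[(W-1)^2]\leq C\E[I_k]$. Hence $\E[\log W]\geq-C\E[I_k]$. Summing over $k$ gives
\[
\E[H_n(0)]\geq n\lambda(\beta)-C\eps n-C\sum_{k<n}\E[I_k].
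\]
On the other hand, Lemma~\ref{lem:compare} gives
\[
\E[H_n(0)]\leq n\big(\lambda(\beta)+\mathfrak f(\beta)+C\eps+o(1)\big),\qquad\log\E[e^{H_n(0)}]\geq n(\lambda(\beta)-C\eps)-2\beta.
\]
Since $\mathfrak f(\beta)<0$ by Theorem~\ref{thmx:polymer}(iv), both claims follow for small $\eps$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:transition}]
Choose the exponents \eqref{eq:exponents} for $\beta_0\coloneqq\beta_c-\eta$. The constants in Sections~\ref{sec:kernel} and~\ref{sec:moments} depend on $\beta$ only through an upper bound for $\beta$ and through the constant in Theorem~\ref{thmx:polymer}(iii), which is monotone. So a single $\eps$ gives Proposition~\ref{prop:key}(i) and \eqref{eq:weighted} for all $\beta\leq\beta_0$. These imply that the variance is bounded and that $\E[I_n]\leq n^{-\kappa+o(1)}$, which is summable.

In the proof of Theorem~\ref{thm:strong}, the constants are uniform in $\beta\leq1/\eta$, and $\mathfrak f(\beta)\leq\mathfrak f(\beta_c+\eta)<0$ for $\beta\geq\beta_c+\eta$. Hence a single $\eps$ works on $[\beta_c+\eta,1/\eta]$ as well.
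\end{proof}

\end{document}
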